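# Near-critical Kac–Blume–Capel dynamics at all times: equilibrium, mixing profile and spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shen and Weber proved that the Glauber dynamics of the two-dimensional Kac–Blume–Capel model converges to the dynamical $\Phi^4_2$ or $\Phi^6_2$ model, on bounded time intervals and for well-prepared initial data. We prove that the convergence is uniform over all times, we treat arbitrary initial configurations, and we show that the tricritical Gibbs measure converges to the $\Phi^6_2$ measure. We also prove that the total variation mixing profile of the full spin chain, and each eigenvalue of its generator, converge to those of the SPDE. This gives sharp asymptotics for the mixing time and the spectral gap. The proofs also apply to the Ising–Kac model and to stable multicritical points of every order.

## 1. Introduction

### 1.1 Previous results

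Mourrat and Weber [MW] proved that the two-dimensional Ising–Kac dynamics converges to the dynamical $\Phi^4_2$ model. Shen and Weber [SW] treated the Blume–Capel model, obtaining $\Phi^4_2$ along a critical curve and $\Phi^6_2$ at the tricritical point. Iberti [I] obtained $\Phi^{2n}_2$ from general single-spin laws. There are Ising analogues in three dimensions [GMW] and on the Sierpiński gasket [CY]. All these theorems concern bounded time intervals and convergent initial fields.

For the Ising model, Hairer and Iberti [HI] proved that the Gibbs measure converges to the $\Phi^4_2$ measure, following earlier work at large mass [CMP]. The order of the critical mixing time is known for the mean-field Ising model [DLP], and log-Sobolev bounds for near-critical Ising models are proved in [BD].

I know of no earlier proof of the tricritical equilibrium limit. Nor do I know of a result identifying the limiting mixing profile or spectral gap of any of these two-dimensional models, including the Ising model.

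### 1.2 Setting

Fix $n\ge2$. For small $\gamma>0$ put
$$m=2n-1,\quad N=\lfloor\gamma^{-n}\rfloor,\quad \varepsilon=\tfrac2{2N+1},\quad \alpha=\gamma^{2n-2},\quad \ell=\log(1/\gamma).$$
Then $\varepsilon^2=\alpha\gamma^2(1+O(\gamma^2))$ and $\varepsilon\ge\alpha/2$. Let $\Lambda=\varepsilon\mathbb Z^2/2\mathbb Z^2\subset\mathbb T^2=\mathbb R^2/2\mathbb Z^2$ and $\Omega=\{-N,\dots,N\}^2$. Write $\hat f(\omega)=\sum_{x\in\Lambda}f(x)e^{-i\pi\omega\cdot x}$. Let $\operatorname{Ext}f$ be the trigonometric polynomial with frequencies in $\Omega$ that agrees with $f$ on $\Lambda$.

Let $\mathfrak K:\mathbb R^2\to[0,1]$ be radial, $C^2$ and supported in the ball of radius 3, with $\int\mathfrak K=1$ and $\int|x|^2\mathfrak K=4$. Let $J$ be the probability on $\Lambda$ with $J(0)=0$ and $J(x)\propto\mathfrak K(\gamma x/\varepsilon)$ otherwise. Put $Kf=J*f$.

The single-spin law $\zeta_\gamma$ is symmetric and has a fixed finite number of atoms in $[-S,S]$. Their positions and weights converge to those of a law $\zeta_0$ with the same number of atoms. The inverse temperature is $\beta=\beta_c+O(\gamma)$, with $\beta_c>0$. The Gibbs measure is
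$$\pi_\gamma(\sigma)\propto\exp\Big(\frac\beta2\sum_x\sigma_x\,K\sigma(x)\Big)\prod_x\zeta_\gamma(\sigma_x).$$
Let $\zeta^h(s)\propto e^{\beta hs}\zeta_\gamma(s)$, let $g_\gamma(h)$ be the mean of $\zeta^h$, and let $g_0=\lim g_\gamma$.

In the Glauber chain, each site $y$ rings **at rate $1/\alpha$** and is then resampled from $\zeta^{h_y}$, where $h=K\sigma$. Its semigroup is $P^\gamma_t$. The rescaled field is $X=\gamma^{-1}K\sigma$, and $X_\gamma=\operatorname{Ext}X$.

Fix reals $\mathfrak a_1,\mathfrak a_3,\dots,\mathfrak a_m$ with $b:=-\mathfrak a_m>0$. The limiting equation is
$$d\Phi=\Big(\Delta\Phi+\sum_{k=1}^n\mathfrak a_{2k-1}:\!\Phi^{2k-1}\!:\Big)dt+\sqrt{2/\beta_c}\,dW.\tag{1}$$
As in [SW], Wick powers refer to the mean-zero free field $\mu_0$ with covariance $(-\beta_c\Delta)^{-1}$. Splitting a field $\phi$ into its average $\bar\phi$ and the remainder $\phi^\perp$, the $\Phi^{2n}_2$ measure is
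$$\mu(d\phi)\propto\exp\Big(\beta_c\sum_k\frac{\mathfrak a_{2k-1}}{2k}\int:\!\phi^{2k}\!:\Big)\,d\bar\phi\,\mu_0(d\phi^\perp).$$

Fix a sufficiently small $\nu\in(0,1/(200n)]$. Let $E$ be the closure of the smooth functions in the Besov space $\mathcal C^{-\nu}$. We use the following known facts, which hold for every $n$.

* **(K1)** Equation (1) defines a Markov process on $E$ with continuous paths, whose law depends continuously on the initial point [DPD], [TW, §§3–4]. Its semigroup is denoted $\mathsf P_t$.
* **(K2)** For $t>0$, the map $x\mapsto\mathsf P_t(x,\cdot)$ is continuous in total variation [TW, §5].
* **(K3)** The measure $\mu$ is reversible [DPD], [RZZ]. It is equivalent to a massive free field, so it has full support and no atoms.

Let $H_k(u,c)=e^{-c\partial_u^2/2}u^k$ be the Hermite polynomials, and set
$$\mathfrak c=\frac\alpha{4\beta_c}\sum_{\omega\in\Omega\setminus0}\frac{\hat J(\omega)^2}{1-\hat J(\omega)},\qquad \mathcal P(u)=\sum_k\mathfrak a_{2k-1}H_{2k-1}(u,\mathfrak c),\qquad F(u)=\frac{\gamma^{-1}g_\gamma(\gamma u)-u}{\alpha}.$$
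Call a sequence of initial configurations *prepared with limit $x$* if $X_\gamma$ converges in law in $D(\mathbb R_+,E)$ to the solution of (1) started at $x$. We use three properties of the model.

* **(A1) Tuning.** The Taylor coefficients of $F-\mathcal P$ at $0$ of degree at most $m$ are $O(\gamma)$.
* **(A2) Stability.** $g_0(h)<h$ for all $h>0$.
* **(A3) Finite-time convergence.** Initial configurations with $X_\gamma(0)\to x$ in $\mathcal C^{-\nu'}$ for every $\nu'>0$ are prepared with limit $x$.

**All three hold in both nonlinear regimes of [SW].** There $\zeta_\gamma\propto a\delta_{-1}+\delta_0+a\delta_1$ with $a\to a_c$, and $\beta_c=1+1/(2a_c)$. Either $n=2$ and $a_c>1/4$, or $n=3$, $a_c=1/4$ and $\mathfrak a_5=-9/20$. The parameters are chosen in [SW, §2] so that (A1) holds. Property (A2) follows from
$$1-g_0'(h)=\frac{(1+2a_c)(4a_c-1)w+4a_c^2w^2}{(1+2a_c+2a_cw)^2},\qquad w=\cosh(\beta_ch)-1.$$
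The main theorem of [SW] says that initial fields which converge in $\mathcal C^{-\nu}$, and are bounded in $\mathcal C^{-\nu'}$ for some $\nu'<\nu$, are prepared. This gives (A3).

For the Ising model $g_0=\tanh$, and (A1) and (A3) are in [MW]. Section 6 gives examples for every $n$.

### 1.3 The result

Define
$$d_\gamma(t)=\max_\sigma\|P_t^\gamma(\sigma,\cdot)-\pi_\gamma\|_{TV},\qquad d(t)=\sup_{x\in E}\|\mathsf P_t(x,\cdot)-\mu\|_{TV}.$$
The first distance is taken on the full space of spin configurations.

**Theorem.** *For the Kac–Blume–Capel model in its $\Phi^4_2$ and $\Phi^6_2$ regimes, and more generally under (A1)–(A3), the following hold as $\gamma\to0$.*

**(a) Arbitrary initial data.** *For all $\nu'>0$ and $1\le p<\infty$, uniformly in small $\gamma$ and in $t>0$,*
$$\max_\sigma\mathbb E_\sigma\|X_\gamma(t)\|^p_{\mathcal C^{-\nu'}}\le C(t\wedge1)^{-p/(2n-2)}.$$
*Every sequence of initial configurations has a subsequence along which, for every $t>0$, $X_\gamma(t+\cdot)$ converges in law to a solution of (1). For the maximal ("all plus") configuration, no subsequence is needed.*

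**(b) Equilibrium.** *Under $\pi_\gamma$, the law of $X_\gamma$ converges to $\mu$, and all smeared correlation functions converge.*

**(c) Uniformity in time.** *Let $\operatorname{dist}$ metrize weak convergence on $D(\mathbb R_+,E)$. For prepared data with limit $x$, and $\Phi(0)=x$,*
$$\sup_{t\ge0}\operatorname{dist}\big(\operatorname{Law}X_\gamma(t+\cdot),\operatorname{Law}\Phi(t+\cdot)\big)\to0.$$
*For arbitrary initial data and any $t_\gamma\to\infty$, $X_\gamma(t_\gamma+\cdot)$ converges in law to the stationary solution.*

**(d) Mixing profile.** *For every $t>0$, $d_\gamma(t)\to d(t)$. The function $d$ is a decreasing homeomorphism from $(0,\infty)$ onto $(0,1)$. For prepared $\sigma_\gamma$ with limit $x$,*
$$\|P^\gamma_t(\sigma_\gamma,\cdot)-\pi_\gamma\|_{TV}\to\|\mathsf P_t(x,\cdot)-\mu\|_{TV}.$$

**(e) Spectrum.** *Minus the generator of $\mathsf P_t$ on $L^2(\mu)$ has discrete spectrum $0=\lambda_0<\lambda_1\le\cdots$. The corresponding eigenvalues of the chain, counted with multiplicity, satisfy $\lambda^\gamma_j\to\lambda_j$ for every $j$.*

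In particular, the tricritical Blume–Capel chain with rate-one clocks satisfies
$$t_{\rm mix}(\delta)\sim d^{-1}(\delta)\,\gamma^{-4}\quad(0<\delta<1),\qquad \text{gap}\sim\lambda_1\gamma^4,$$
and it has no cutoff. In the $\Phi^4_2$ regime, and for the Ising model, the same holds with $\gamma^2$ in place of $\gamma^4$.

For the Ising model, (b) and the stationary case of the bound in (a) are due to [HI]. To my knowledge the remaining statements are new.

The proof rests on two estimates for the spin chain, neither of which uses (A3). Proposition 9 bounds the field and its Wick powers uniformly over initial configurations. Proposition 10 shows that typical configurations with macroscopically close fields become close in total variation, even if they differ at a positive fraction of sites.

We use the decomposition of [DPD] and the martingale approach to Wick powers of [MW]. The use of a maximum principle is inspired by [MoW]. The coupling is a jump-process version of coupling by change of measure [W]. The identification of the equilibrium limit follows [HI].

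**Conventions.** Throughout, $\gamma$ is small and $0<\kappa\le1/(100n)$. Constants $c,C$ and $o(1)$ terms are uniform in the initial configurations, and the constants do not depend on $\gamma$. The norm $\|\cdot\|_{L^p}$ refers to the probability space. An event is *negligible* if its probability is at most $Ce^{-c\ell^3}$.

## 2. Deterministic estimates

### 2.1 Kernels and norms

The operator $L=\alpha^{-1}(K-1)$ generates a random walk. Let $q_t$ be the probability kernel of $e^{tL}K$. By [MW, §8] (see also [SW, §5]),
$$1-\hat J(\omega)\ge c\,(\alpha|\omega|^2\wedge1),\qquad|\hat J(\omega)|\le C/(\alpha|\omega|^2).$$
These are estimates on the unscaled Kac kernel, so they hold for every $n$. Treating $\alpha|\omega|^2\le1$ and $\alpha|\omega|^2>1$ separately gives
$$|\hat q_t(\omega)|\le C\big(1+(t+\alpha)|\omega|^2\big)^{-1}.\tag{2}$$
Parseval's identity, Fourier inversion and $\max J\le C\gamma^2$ then give, for $t\le1$,
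$$\sum_xq_t(x)^2\le\frac{C\varepsilon^2}{t+\alpha},\qquad\max q_t\le C\Big(\gamma^2\wedge\frac{\varepsilon^2\ell}{t+\alpha}\Big).\tag{3}$$

Put
$$\Gamma=\varepsilon^{-2}\int_0^1q_r*q_r\,dr,\qquad\mathfrak c(t)=\frac2{\beta_c\varepsilon^2}\int_0^t\sum_xq_r(x)^2dr.$$
By (2), $\int_0^1\hat q_r(\omega)^2dr\le C/(1+|\omega|^2)$. Fourier inversion and the Hausdorff–Young inequality yield
$$0\le\Gamma\le C\ell,\qquad\varepsilon^2\sum_x\Gamma(x)^p\le C_p\quad(1\le p<\infty).\tag{4}$$
Since $\mathfrak c=(2\beta_c)^{-1}\sum_{\omega\ne0}\int_0^\infty\hat q_r(\omega)^2dr$, (2) also gives, for $t\le1$,
$$\mathfrak c+\mathfrak c(t)\le C\ell,\qquad|\mathfrak c-\mathfrak c(t)|\le C\log(2/t).\tag{5}$$

Write $\nabla_zf=f(\cdot+z)-f$ and $|\psi|_1=\sum_x|\psi(x)|$. For functions on $\Lambda$ define
$$\|f\|_\kappa=\|f\|_\infty+\max_{z\ne0}\frac{\|\nabla_zf\|_\infty}{|z|^\kappa},\qquad|\psi|_{1,\kappa}=|\psi|_1+\max_{z\ne0}\frac{|\nabla_z\psi|_1}{|z|^\kappa},$$
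$$\|f\|_{-\kappa}=\sup\Big\{\sum_xf(x)\psi(x):|\psi|_{1,\kappa}\le1\Big\}.$$
The operator $K$ is a contraction for these norms. Directly from the definitions,
$$\|ff'\|_{-\kappa}\le\|f\|_{-\kappa}\|f'\|_\kappa,\qquad\|f\|_{-\kappa}\le\|f\|_\infty\le C\varepsilon^{-\kappa}\|f\|_{-\kappa},\qquad\|f\|_\kappa\le C\varepsilon^{-\kappa}\|f\|_\infty.\tag{6}$$

Let $G_r$ be the probability kernel of the nearest-neighbour heat semigroup on $\Lambda$. For $r\le2$ it satisfies $G_r\le C\varepsilon^2/r$ and $\sum_z G_r(z)|z|^2\le Cr$.

**Lemma 1.**

1. For $0<t\le1$, $\|e^{tL}f\|_\kappa\le Ct^{-2\kappa}\|f\|_{-\kappa}$.
2. $c\|\operatorname{Ext}f\|_{\mathcal C^{-2\kappa}}\le\|f\|_{-\kappa}\le C\|\operatorname{Ext}f\|_{\mathcal C^{-\kappa/2}}$.
3. Let $p>4/\kappa$. If a random $f$ satisfies $\|G_r*f(x)\|_{L^p}\le Ar^{-\kappa/4}$ for all $x$ and $r\le1$, then $\mathbb E\|f\|^p_{-\kappa}\le CA^p$.

*Proof.* (1) Put $r=\sqrt{t+\alpha}$. By (2) and $|e^{i\pi\omega\cdot z}-1|^2\le C|\omega||z|$, we have $\sum|\nabla_zq_t|^2\le C\varepsilon^2|z|r^{-3}$. Also $\sum q_t(x)|x|^2\le Cr^2$.

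Let $|z|\le r$ and $B\ge2$. Cauchy–Schwarz on $\{|x|\le Br\}$ and Chebyshev's inequality outside this set give
$$|\nabla_zq_t|_1\le CB(|z|/r)^{1/2}+CB^{-2}.$$
Optimising in $B$ gives $|\nabla_zq_t|_1\le C(|z|/r)^{1/3}$. This bound is trivial for $|z|>r$.

The kernel of $e^{tL}$ is $\bar q_t=e^{-t/\alpha}\delta_0+\int_0^t\alpha^{-1}e^{-(t-s)/\alpha}q_s\,ds$. Split the integral at $t/2$. Since $|z|\ge\alpha/2$ for $z\neq0$,
$$|\nabla_z\bar q_t|_1\le Ce^{-t/(2\alpha)}+C(|z|/\sqrt t)^{1/3}\le C(|z|/t)^{1/3}.$$
The left side is at most 2, so the exponent $1/3$ may be lowered. Moreover $|\nabla_z\nabla_{z'}\bar q_t|_1\le2(|\nabla_z\bar q_t|_1|\nabla_{z'}\bar q_t|_1)^{1/2}$. Hence $|\bar q_t|_{1,\kappa}\le Ct^{-\kappa}$ and $|\nabla_z\bar q_t|_{1,\kappa}\le C|z|^\kappa t^{-2\kappa}$, which proves the claim.

(2) Let $f_j$ be the $j$-th Littlewood–Paley block of $\operatorname{Ext}f$. If $2^j\le N/4$, then $f_j(x)=\sum_y\varepsilon^2\eta_j(x-y)f(y)$, where the Littlewood–Paley kernel satisfies
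$$|\eta_j(x)|+2^{-j}|\nabla\eta_j(x)|\le C4^j(1+2^j|x|)^{-3}.$$
Thus $\|f_j\|_\infty\le C2^{j\kappa}\|f\|_{-\kappa}$. If $2^j>N/4$, the Lebesgue constant of trigonometric interpolation and (6) give $\|f_j\|_\infty\le C\ell^2\|f\|_\infty\le C2^{2j\kappa}\|f\|_{-\kappa}$. This proves the first inequality.

For the second, let $\varphi_j$ be the product Fejér kernel of degree $\lfloor c2^j\rfloor$, normalised to be a probability on $\Lambda$. For $j\ge0$ with $f_j\neq 0$, and $c$ small, we have $\varphi_j*f_j=0$ and $\sum\varphi_j(z)|z|^\kappa\le C2^{-j\kappa}$. Writing $\sum f_j\psi=\sum f_j(\psi-\varphi_j*\psi)$ gives $\|f_j\|_{-\kappa}\le C2^{-j\kappa}\|f_j\|_\infty$. For $j=-1$ this follows from (6). Now sum over $j$.

(3) Telescoping gives
$$\sum f\psi=\sum(G_1*f)\psi+\sum_{j\ge1}\sum(G_{2^{-j}}*f)(\psi-G_{2^{-j}}*\psi).$$
Therefore $\|f\|_{-\kappa}\le C\sum_{j\ge0}2^{-j\kappa/2}\|G_{2^{-j}}*f\|_\infty$. By Jensen's inequality, $\|G_r*f\|_\infty^p\le Cr^{-1}\varepsilon^2\sum_x|G_{r/2}*f(x)|^p$. The series converges in $L^p$ because $1/p<\kappa/4$. ∎

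### 2.2 The nonlinearity

**Lemma 2.** The function $F$ is odd and $u\mapsto u+\alpha F(u)$ is increasing. Moreover
$$F(u)\le-cu^m\ \text{ on }[\ell,2S/\gamma],\qquad|F-\mathcal P|\le\gamma^{1/2}\ \text{ and }\ |F'|\le\ell^C\ \text{ on }[-2\ell^3,2\ell^3].$$
The variance of $\zeta_\gamma$ is $1/\beta_c+O(\gamma)$.

*Proof.* The function $g_\gamma$ is odd, $g'_\gamma(h)=\beta\operatorname{Var}\zeta^h>0$, and each derivative of $g_\gamma$ is bounded uniformly in $\gamma$. By (A1),
$$|F(u)-\mathcal P(u)|\le C\gamma(1+|u|^m)+C\gamma^2|u|^{m+2},$$
and a similar bound holds for the derivative. Since $\mathfrak c\le C\ell$, this proves the bounds on $[-2\ell^3,2\ell^3]$. It also proves $F(u)\le-cu^m$ on $[\ell,h_0/\gamma]$ for a small constant $h_0$.

For $h=\gamma u\in[h_0,2S]$, (A2) and uniform convergence give $F(u)=\gamma^{-m}(g_\gamma(h)-h)\le-c\gamma^{-m}$. Finally, $\beta\operatorname{Var}\zeta_\gamma=1+\alpha F'(0)=1+O(\gamma)$. ∎

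**Lemma 3 (maximum principle).** Let $f$ be odd. Assume that $s\mapsto s+\alpha f(s)$ is increasing on $[-I,I]$ and that $f(s)\le-cs^m$ on $[s_0,I]$, where $s_0\ge0$. Suppose that
$$\partial_tw=Lw+Kf(w+u),\qquad\|u\|_\infty\le U,\qquad\|w\|_\infty+U\le I.$$
Then $\|w(t)\|_\infty\le U+s_0+\min\{\|w(0)\|_\infty,Ct^{-1/(m-1)}\}$.

*Proof.* The function $\bar w=\max_xw$ is Lipschitz in time. At a point $x$ where the maximum is attained, monotonicity gives
$$\alpha\partial_tw(x)=K[w+\alpha f(w+u)](x)-\bar w\le\alpha K[f(\bar w+u)](x).$$
So $y=\bar w-U-s_0$ satisfies $y'\le-cy^m$ almost everywhere on $\{y>0\}$. Integrate this inequality, and apply the same argument to $-w$. ∎

**Lemma 4.** Suppose that on $[0,1]$
$$\partial_tv=Lv+K\Big(-bv^m+\sum_{j<m}A_jv^j\Big),\qquad\|v\|_\infty\le\ell^4.$$
Put $\mathcal N=1+\sum_j\big(\int_0^1\|A_j(t)\|_{-\kappa}^{4m}dt\big)^{1/(4m)}$. Then
$$\|v(t)\|_\infty\le C\mathcal N^2t^{-1/(m-1)},\qquad\|v(t)\|_\kappa\le C\mathcal N^4t^{-1}.$$

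*Proof.* We first prove a local estimate. Let $B\ge1$ be a constant to be fixed. Suppose $\|v\|_\infty\le R$ on $[s,s+\tau]\subset[0,1]$, where $R\ge1$ and $\tau=BR^{-(m-1)}$. Set
$$y=R+\sup_{r\le\tau}r^{2\kappa}\|v(s+r)\|_\kappa,\qquad u(t)=\int_s^te^{(t-r)L}K\sum_{j<m}A_jv^j\,dr.$$
For $j<m$ we have $\|v^j(s+r)\|_\kappa\le CR^{m-2}yr^{-2\kappa}$. Put $\theta=\frac1{4m}+4\kappa\le\frac1{2(m-1)}$. Lemma 1(1), (6) and Hölder's inequality give
$$\|u\|_\kappa\le C\mathcal NR^{m-2}\tau^{1-\theta}y\le CB\mathcal NR^{-1/2}y.$$
By Duhamel's formula, $y\le CR+C\tau R^m+CB\mathcal NR^{-1/2}y$. So if $R\ge C_B\mathcal N^2$ with $C_B$ large, then
$$y\le CBR,\qquad\|u\|_\infty\le R/16.\tag{7}$$

If also $R\le2\ell^4$, Lemma 3 applies to $w=v-u$ with $f(s)=-bs^m$, $s_0=0$ and $I=4\ell^4$. Fixing $B$ large, we obtain
$$\|v(s+\tau)\|_\infty\le R/8+CB^{-1/(m-1)}R\le R/4.\tag{8}$$

Now let $\Theta=\max_{t\le1}t^{1/(m-1)}\|v(t)\|_\infty$ be attained at $t_*$, and take $R=2\|v(t_*)\|_\infty\ge2\Theta$. Then $\|v\|_\infty\le R$ on $[t_*/2,t_*]$, and $\tau=B(2\Theta)^{-(m-1)}t_*$. If $\Theta$ exceeded a large multiple of $\mathcal N^2$, then (8) would apply with $s=t_*-\tau$ and give $R/2\le R/4$. This proves the first bound.

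For the second, apply (7) with $s=t-\tau$ and $R=C'\mathcal N^2t^{-1/(m-1)}$, where $C'$ is large. This gives $\|v(t)\|_\kappa\le CR\tau^{-2\kappa}\le CR^2$. ∎

## 3. Bounds from arbitrary initial configurations

We use two standard inequalities for a martingale $Y$ starting at zero. If $|\Delta Y|\le a$ and $\langle Y\rangle\le V$, then
$$\mathbb P(\sup|Y|\ge r)\le2\exp\big(-r^2/(2V+2ar)\big).\tag{9}$$
For $p\ge2$,
$$\|\sup|Y|\|_{L^p}\le C_p\|\langle Y\rangle^{1/2}\|_{L^p}+C_p\|\sup|\Delta Y|\|_{L^p}.\tag{10}$$

The spins satisfy $d\sigma_y=\alpha^{-1}(g_\gamma(h_y)-\sigma_y)dt+dM_y$. The martingales $M_y$ have bounded jumps and no common jumps, and
$$d\langle M_y\rangle=\alpha^{-1}\sum_s(s-\sigma_y)^2\zeta^{h_y}(s)\,dt.\tag{11}$$
Consequently $dX=(LX+KF(X))dt+\gamma^{-1}K\,dM$.

For $s\le t\le1$ define
$$Z_s^t(x)=\gamma^{-1}\sum_y\int_0^sq_{t-r}(x-y)\,dM_y(r),\qquad Z(t)=Z^t_t.$$
By (3), the martingale $s\mapsto Z^t_s(x)$ has jumps at most $C\gamma$ and bracket at most $C\ell$. The remainder $v=X-Z$ solves
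$$\partial_tv=Lv+KF(v+Z).\tag{12}$$

**Lemma 5.** From any initial configuration, outside a negligible event, for all $t\le1$,
$$\|Z(t)\|_\infty\le\ell^2,\qquad\|X(t)\|_\infty\le3\ell^2+\min\{\|X(0)\|_\infty,Ct^{-1/(m-1)}\}.$$

*Proof.* Take a grid of $O(1/\alpha)$ points in $[0,1]$ with mesh at most $\alpha$. If $t'$ is the first grid point with $t'\ge t$, then $Z(t)=e^{-(t'-t)L}Z_t^{t'}$. Hence $\|Z(t)\|_\infty\le e^2\|Z^{t'}_t\|_\infty$. The first bound follows from (9) and a union bound over $t'$ and $x$. The second follows from (12) and Lemmas 2 and 3. ∎

Call a configuration *tame* if $\|X\|_\infty\le\ell^3$. From a tame configuration, $\|X(t)\|_\infty\le2\ell^3$ on $[0,1]$ outside a negligible event.

The next lemma averages the microscopic spins in the bracket. It also applies to the coupled pair of Section 4. Let $\xi_y$ be a bounded function of the spin, or pair of spins, at $y$. Let $\bar\xi_y(r)$ be its mean under the update law at time $r$.

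**Lemma 6.** Suppose $|\bar\xi_y(r)|\le C\gamma\ell^3$ for all $y$ and all $r$ before a stopping time $\tau$. Let $t\le1$, and let $u(r)\in[(t-r)/2,1]$ be deterministic. Then for $p\geq2$,
$$\Big\|\int_0^{t\wedge\tau}\varepsilon^{-2}\sum_yq_{u(r)}(x-y)^2\xi_y(r)\,dr\Big\|_{L^p}\le C\Big(\gamma\ell^4+\frac\alpha{t+\alpha}\Big).$$

*Proof.* We have $d\xi_y=\alpha^{-1}(\bar\xi_y-\xi_y)dr+dM_y^\xi$. The martingales $M^\xi_y$ have bounded jumps, no common jumps, and bracket rates at most $C/\alpha$. For $r\le\tau$,
$$\xi_y(r)=O(e^{-r/\alpha}+\gamma\ell^3)+\int_0^re^{-(r-r')/\alpha}dM^\xi_y(r').$$

Fix $r$ and put $w_y=\varepsilon^{-2}(u(r)+\alpha)q_{u(r)}(x-y)^2$. By (3), $\sum w_y\le C$ and $\max w_y\le C\gamma^2\ell$. By (10), the $w$-weighted sum of the stochastic integrals has $L^p$ norm at most $C\gamma\ell^{1/2}$.

The quantity to be estimated is therefore at most $C\int_0^t\frac{e^{-r/\alpha}+\gamma\ell^3}{t-r+\alpha}dr$. To conclude, use $\frac{t+\alpha}{t-r+\alpha}\le1+r/\alpha$ in the first term. ∎

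**Lemma 7.** Fix $t\le1$ and put $W_s^k(x)=H_k(Z^t_s(x),\langle Z^t(x)\rangle_s)$. For $k\ge0$, $p\ge2$, $s\le t$ and every deterministic $\psi\ge0$,
$$\Big\|\sum_x\psi(x)W^k_s(x)\Big\|_{L^p}^2\le C\sum_{x,x'}\psi(x)\psi(x')\Gamma(x-x')^k+\gamma^2\ell^C|\psi|_1^2.$$

*Proof.* Write $Y=Z^t(x)$. Itô's formula and $\partial_cH_k=-\binom k2H_{k-2}$ give
$$W^k_s=k\int_0^sW_-^{k-1}dY+\binom k2\int_0^sW^{k-2}_-\,d([Y]-\langle Y\rangle)+\sum_{j\ge3}\binom kj\sum_{r\le s}W^{k-j}_{r-}(\Delta Y_r)^j.$$
The martingale $[Y]-\langle Y\rangle$ has jumps at most $C\gamma^2$ and bracket at most $C\gamma^2\ell$. By (10), each moment of $\sup_s|W_s^j|$ and of $[Y]_t$ is at most $\ell^C$. Also $\sum|\Delta Y|^j\le C\gamma[Y]$ for $j\ge3$. So the last two terms have $L^p$ norm at most $\gamma\ell^C$.

Sum the formula against $\psi$. Applying (10) and Minkowski's inequality to the first term gives
$$\Big\|\sum_x\psi W^k_s\Big\|_{L^p}^2\le\frac C{\varepsilon^2}\sum_y\int_0^s\Big\|\sum_x\psi(x)q_{t-r}(x-y)W^{k-1}_r(x)\Big\|^2_{L^p}dr+\gamma^2\ell^C|\psi|_1^2.$$
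The claim is trivial for $k=0$. For the induction step, apply it to the functions $\psi\,q_{t-r}(\cdot-y)$ and use
$$\varepsilon^{-2}\sum_y\int_0^sq_{t-r}(x-y)q_{t-r}(x'-y)\,dr\le\Gamma(x-x')\le C\ell.\qquad∎$$

**Lemma 8.** From a tame configuration, $\mathbb E\|H_k(Z(t),\mathfrak c)\|^p_{-\kappa}\le C\log^C(2/t)$ for all $k,p$ and $0<t\le1$. For $k=1$ the logarithm can be omitted.

*Proof.* We may take $p$ large. By Jensen's inequality and (4), $\sum_xG_{2r}(x)\Gamma(x)^k\le Cr^{-\kappa/2}$. Lemma 7 with $\psi=G_r(x-\cdot)$, followed by Lemma 1(3), gives $\mathbb E\|W_t^k\|_{-\kappa}^p\le C$. This settles $k=1$.

While $\|X\|_\infty\le2\ell^3$, the sum in (11) equals $2/\beta_c+\xi_y+O(\gamma\ell^3)$, where $\xi_y=\sigma_y^2-1/\beta_c$. During this time $\bar\xi_y=O(\gamma\ell^3)$. Lemmas 5 and 6 therefore give
$$\|\langle Z^t(x)\rangle_t-\mathfrak c(t)\|_{L^{2p}}\le C\Big(\gamma\ell^4+\frac\alpha{t+\alpha}\Big).$$
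It follows that
$$\|H_k(Z(t,x),\mathfrak c(t))-W^k_t(x)\|_{L^p}\le\ell^C\Big(\gamma+\frac\alpha{t+\alpha}\Big)\le C\log^C(2/t).$$
For the last inequality, distinguish $t\le\sqrt\alpha$ from $t>\sqrt\alpha$. Lemma 1(3) now proves the claim with $\mathfrak c(t)$ in place of $\mathfrak c$.

Finally, $H_k(\cdot,\mathfrak c)$ is a fixed linear combination of the polynomials $(\mathfrak c-\mathfrak c(t))^jH_{k-2j}(\cdot,\mathfrak c(t))$. So (5) completes the proof. ∎

**Proposition 9.** For all $k,p$, all initial configurations and all $t>0$,
$$\mathbb E\|X(t)\|_{-\kappa}^p\le C(t\wedge1)^{-p/(m-1)},\qquad\mathbb E\|H_k(X(t),\mathfrak c)\|^p_{-\kappa}\le C(t\wedge1)^{-C}.$$

*Proof.* By the Markov property we may assume $t\le1$. Negligible events contribute $O(1)$, because $|X|\le S/\gamma$.

If $t\le\ell^{-2(m-1)}$, both claims follow from Lemma 5 and (5). Otherwise $\sigma(t/2)$ is tame outside a negligible event. So it suffices to prove the claims for tame initial data.

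For such data, outside a negligible event, (12) has the form required in Lemma 4, with
$$A_0=\mathcal P(Z)+(F-\mathcal P)(X),\qquad A_j=\mathcal P^{(j)}(Z)/j!\quad(1\le j<m).$$
By Lemmas 2 and 8, $\mathcal N$ restricted to the good event has bounded moments of every order.

The first claim follows from Lemmas 4 and 8, since $\|X\|_{-\kappa}\le\|Z\|_{-\kappa}+\|v\|_\infty$. For the second, use also (6) and the identity $H_k(X,\mathfrak c)=\sum_j\binom kjH_j(Z,\mathfrak c)v^{k-j}$. ∎

## 4. From macroscopic closeness to total variation

Put $\mathcal B(t)=\sum_{k=0}^{m-1}\|H_k(X(t),\mathfrak c)\|_{-\kappa}$ and $\mathcal B_*=(\int_0^1\mathcal B(t)^2dt)^{1/2}$.

**Proposition 10.** Given $R,s,\delta>0$, there is $\eta_0>0$ with the following property. For all small $\gamma$ and all tame $\sigma,\sigma'$ with $\|X(\sigma)-X(\sigma')\|_{-\kappa}\le\eta_0$,
$$\|P^\gamma_s(\sigma,\cdot)-P_s^\gamma(\sigma',\cdot)\|_{TV}\le\mathbb P_\sigma(\mathcal B_*>R)+\delta.$$

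*Proof.* We will choose $T\le s\wedge1$ and then $\eta\le1$, both independent of $\gamma$. Set
$$\lambda(t)=\frac2{T-t},\qquad\chi(t)=(1-t/T)^2,\qquad t_1=T(1-\alpha^{\kappa/4}),\qquad t_2=T-2\alpha.$$
Then $\chi'=-\lambda\chi$, and $\alpha\lambda\le1$ on $[0,t_2]$. On $[0,t_1]$ we have $\alpha\lambda\le1/2$ and $\chi\ge\alpha^{\kappa/2}$.

**Step 1: the coupling.** The two processes use the same clocks. When $y$ rings at time $t$, draw a pair $(a,a')$ from the quantile coupling of $\zeta^{h_y}$ and $\zeta^{h'_y}$. Set $\sigma_y=a$. With probability $\alpha\lambda(t)$ let $\sigma'$ copy this value, so that $\sigma'_y=a$. Otherwise set $\sigma'_y=a'$.

Write $D=X'-X$ and $\tilde D=D/\chi$. Let $\tau$ be the infimum of the times $t\le t_2$ at which one of the following holds, with $\inf\emptyset=\infty$:

* (i) $\|X(t)\|_\infty\vee\|X'(t)\|_\infty>2\ell^3$;
* (ii) $t\le t_1$ and $t^{2\kappa}\|\tilde D(t)\|_\kappa>\eta$.

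Copying is switched off after $\tau\wedge t_2$. The process $\sigma$ is an exact Glauber chain. The process $\sigma'$ is not, and Step 5 bounds the error in its law.

The laws $\zeta^h$ are stochastically increasing in $h$. So for $\xi_y=|\sigma'_y-\sigma_y|$ and $t<\tau\wedge t_2$, Lemma 2 gives
$$\bar\xi_y=(1-\alpha\lambda)|g_\gamma(h'_y)-g_\gamma(h_y)|\le(1-\alpha\lambda)(1+\alpha\ell^C)\gamma|D(y)|\le C\gamma\ell^3.\tag{13}$$
Let $M^D_y$ be the martingale part of $\sigma'_y-\sigma_y$. Its bracket rate is at most $C\alpha^{-1}(\xi_y+\bar\xi_y)$. Up to time $\tau\wedge t_2$,
$$dD=\big[(1-\alpha\lambda)\big(LD+K(F(X')-F(X))\big)-\lambda D\big]dt+\gamma^{-1}K\,dM^D.$$

Put $\vartheta(t)=\int_0^t(1-\alpha\lambda)$ and $\Xi=(F(X')-F(X))/\chi$. For $t\le\tau\wedge t_1$,
$$\tilde D(t)=e^{\vartheta(t)L}D(0)+\int_0^te^{(\vartheta(t)-\vartheta(r))L}K\Xi(r)\,\vartheta'(r)\,dr+Y(t),\tag{14}$$
where
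$$Y(t,x)=\gamma^{-1}\sum_y\int_0^{t\wedge\tau}q_{\vartheta(t)-\vartheta(r)}(x-y)\,\chi(r)^{-1}dM^D_y(r).$$

**Step 2: the noise $Y$ is small.** Fix $t'\le t_1$ and $x$. Consider the martingale obtained from $Y(t',x)$ by varying only the upper limit of integration. By (10), (13) and Lemma 6, its supremum has $L^p$ norm at most
$$C\alpha^{-\kappa/2}\Big(\gamma\ell^4+\frac\alpha{t'+\alpha}\Big)^{1/2}\le C\alpha^{3\kappa/2}(t')^{-2\kappa}.$$
Apply the grid argument of Lemma 5 and a union bound with $p$ large. With probability $1-o(1)$ this gives $\sup_{t\le t_1}t^{2\kappa}\|Y(t)\|_\infty\le\alpha^{5\kappa/4}$. On that event, (6) yields
$$\sup_{t\le t_1}t^{2\kappa}\|Y(t)\|_\kappa\le C\alpha^{\kappa/4}.\tag{15}$$

**Step 3: excluding (ii).** For $r<\tau\wedge t_1$, Lemma 2 gives
$$\Xi=\sum_{j=1}^m\frac{\mathcal P^{(j)}(X)}{j!}\chi^{j-1}\tilde D^j+O(\gamma^{1/2}\alpha^{-\kappa/2}).$$
Hence $\|\Xi(r)\|_{-\kappa}\le C\mathcal B(r)r^{-2m\kappa}\eta+o(1)$.

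Suppose that $\mathcal B_*\le R$ and that (15) holds. Then (14), Lemma 1(1) and Cauchy–Schwarz give, for $t\le\tau\wedge t_1$,
$$t^{2\kappa}\|\tilde D(t)\|_\kappa\le C_0\eta_0+C_0RT^{1/4}\eta+o(1),$$
where $C_0$ does not depend on $R,T,\eta$. Fix $T$ with $C_0RT^{1/4}\le1/2$, and put $\eta_0=\eta/(4C_0)$. The right side is then less than $\eta$ for small $\gamma$.

If $\tau$ were caused by (ii), right-continuity would make the left side at least $\eta$ at $t=\tau$. Therefore, using Lemma 5 for $\sigma$,
$$\mathbb P(\tau\le t_2)\le\mathbb P_\sigma(\mathcal B_*>R)+\mathbb P\Big(\sup_{t\le t_2}\|X'(t)\|_\infty>2\ell^3\Big)+o(1).\tag{16}$$

**Step 4: the discrepancies die out.** Put
$$V=\gamma^{-1}\varepsilon^2\sum_y\xi_y,\qquad\bar V(t)=\mathbb E[V(t)\mathbf 1_{t<\tau}].$$
Then $\varepsilon^2\sum|D|\le V\le C/\gamma$. Before $\tau$, by (13), the drift of $V$ is at most
$$\alpha^{-1}\Big[(1-\alpha\lambda)(1+\alpha\ell^C)\,\varepsilon^2\sum|D|-V\Big].$$
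Since $V\ge0$, killing at $\tau$ preserves the upper bounds obtained from this drift.

On $[T/2,t_1]$, before $\tau$, we have $\|D\|_\infty\le C_T\chi$. Also $\chi(r)\le(1+(t_1-r)/\alpha)^2\chi(t_1)$ for $r\le t_1$. Hence
$$\bar V(t_1)\le C\gamma^{-1}e^{-(t_1-T/2)/\alpha}+C_T\int_{T/2}^{t_1}\alpha^{-1}e^{-(t_1-r)/\alpha}\chi(r)\,dr\le C_T\chi(t_1).$$

On $[t_1,t_2]$ the drift is at most $(\ell^C-\lambda)V$, and $\ell^C(T-t_1)\to0$. Thus
$$\bar V(t)\le C_T\chi(t),\qquad t_1\le t\le t_2.\tag{17}$$
A single discrepancy contributes at least $c\varepsilon^2/\gamma$ to $V$. It follows that
$$\mathbb P\big(\tau>t_2,\ \sigma(t_2)\ne\sigma'(t_2)\big)\le C_T\gamma\varepsilon^{-2}\alpha^2\le C_T\gamma.\tag{18}$$

**Step 5: the cost of copying.** Let $\mathcal H$ be the relative entropy of the law of $\sigma'$ on $[0,t_2]$ with respect to the Glauber chain from the same initial configuration.

Condition on the clocks. Given the joint past, an update of $\sigma'_y$ made while copying is on has law $(1-\alpha\lambda)\zeta^{h'_y}+\alpha\lambda\zeta^{h_y}$. The weights of $\zeta^h$ are bounded below and Lipschitz in $h\in[-S,S]$. Bounding entropy by the chi-square divergence, the entropy of this update relative to $\zeta^{h'_y}$ is at most $C(\alpha\lambda)^2\gamma^2D(y)^2$.

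By convexity, conditioning only on the past of $\sigma'$ cannot increase the expected entropy. Sum over the rings with the chain rule, and then average over the clocks, which have rate $1/\alpha$. This gives
$$\mathcal H\le C\,\mathbb E\int_0^{\tau\wedge t_2}\lambda^2\,\varepsilon^2\sum_yD(y)^2\,dt.$$

Before $\tau\wedge t_1$ we have $\lambda\|D\|_\infty\le2\eta t^{-2\kappa}/T$. After $t_1$ we use $\varepsilon^2\sum D^2\le4\ell^3V$, the bound (17), and $\lambda^2\chi=4/T^2$. Therefore
$$\mathcal H\le C\eta^2/T^2+C_T\ell^3(T-t_1)=C\eta^2/T^2+o(1).$$
By Pinsker's inequality, the law of $\sigma'$ is within total variation distance $\delta_1=C\eta/T+o(1)$ of the true chain.

By Lemma 5, the second probability on the right of (16) is then at most $\delta_1+o(1)$. Combining this with (18) gives
$$\|P^\gamma_{t_2}(\sigma,\cdot)-P^\gamma_{t_2}(\sigma',\cdot)\|_{TV}\le\mathbb P_\sigma(\mathcal B_*>R)+2\delta_1+o(1).$$
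Choose $\eta$ small. The distance is nonincreasing in time and $t_2\le s$, so the proposition follows. ∎

As a consequence, every bounded observable of the spins becomes, after a short time, approximately a Lipschitz function of the macroscopic field.

**Corollary 11.** Given $s\in(0,1]$ and $\delta>0$, there is $A<\infty$ with the following property. For small $\gamma$ and every function $f$ of the spins with values in $[0,1]$, there is an $A$-Lipschitz $\varphi:E\to[0,1]$ such that
$$\max_\sigma\sup_{r\ge s}\mathbb E_\sigma\big|P_s^\gamma f(\sigma(r))-\varphi(X_\gamma(r))\big|\le3\delta.$$

*Proof.* Take $\kappa=2\nu$. Let $\mathcal G$ be the set of tame $\sigma$ with $\mathbb E_\sigma\mathcal B_*^2\le\delta R^2$. For $R$ large, Lemma 5, Proposition 9 and Markov's inequality give $\mathbb P_\sigma(\sigma(r)\notin\mathcal G)\le\delta$ for all $\sigma$ and all $r\ge s$.

Put $u=P^\gamma_sf$. By Proposition 10 and Lemma 1(2), there is $A$ such that
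$$|u(\sigma)-u(\sigma')|\le2\delta+A\|X_\gamma(\sigma)-X_\gamma(\sigma')\|_E\qquad(\sigma,\sigma'\in\mathcal G).$$
Define $\varphi(x)=1\wedge\min_{\sigma'\in\mathcal G}\{u(\sigma')+A\|x-X_\gamma(\sigma')\|_E\}$. Then $|u-\varphi\circ X_\gamma|\le2\delta$ on $\mathcal G$. ∎

## 5. Proof of the Theorem

### 5.1 Part (a)

The moment bound follows from Proposition 9 and Lemma 1(2). For the other assertions we need two observations.

*Random initial data.* Suppose that, along a sequence $\gamma\to0$, the law of $X_\gamma(0)$ converges to $\rho$, and $\mathbb E\|X_\gamma(0)\|_{\mathcal C^{-1/k}}$ is bounded for each $k$. Then $X_\gamma$ converges in law to the solution with initial law $\rho$.

Indeed, with probability arbitrarily close to one, $X_\gamma(0)$ lies in a set of the form $\{x:\|x\|_{\mathcal C^{-1/k}}\le R_k\ \forall k\}$. Such a set is compact in every $\mathcal C^{-\nu'}$. Let $\Psi$ be bounded and continuous on path space. By (A3), (K1) and compactness,
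$$\mathbb E_\sigma\Psi(X_\gamma)-\mathbb E_{X_\gamma(\sigma)}\Psi(\Phi)\to0$$
uniformly over configurations whose field lies in this set. The claim follows.

*Every trigonometric polynomial $x$ is the limit of prepared data.* Choose independent spins, supported on the two extreme atoms, with means $\gamma x(y)$. For $f=X-Kx$, Hoeffding's inequality gives
$$\|G_r*f(y)\|_{L^p}^2\le C\gamma^{-2}\max(G_r*J)\le C(1\wedge\alpha/r).$$
By Lemma 1(3), $\mathbb E\|f\|_{-\kappa}\le C\alpha^{\kappa/4}$ for each $\kappa$. Also $\operatorname{Ext}Kx\to x$. A diagonal choice gives deterministic configurations to which (A3) applies.

Now take arbitrary initial configurations. By the moment bound, along a subsequence $X_\gamma(1/k)$ converges in law for every $k$. By the first observation, $X_\gamma(t+\cdot)$ then converges for each $t>0$ to a solution of (1). The initial laws $\rho_t$ of these solutions satisfy
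$$\rho_{t+s}=\rho_t\mathsf P_s.\tag{19}$$

It remains to treat the maximal configuration. Let $\Psi:E\to\mathbb R$ be a bounded continuous increasing function of finitely many pairings with nonnegative trigonometric polynomials. Such functions determine probability measures on $E$.

The quantile coupling preserves the order of configurations. Also $\int(\operatorname{Ext}f)\psi=\varepsilon^2\sum f\psi$ for trigonometric polynomials $\psi$ of degree at most $N$. Hence $\rho_t(\Psi)\ge\mathsf P_t\Psi(x)$ for every trigonometric polynomial $x$, and by (K1) for every $x\in E$. Therefore
$$\rho_t(\Psi)\ge\sup_x\mathsf P_t\Psi(x)\ge\rho_s(\mathsf P_t\Psi)=\rho_t(\mathsf P_s\Psi)\xrightarrow[s\to0]{}\rho_t(\Psi).$$
So $\rho_t(\Psi)=\sup_x\mathsf P_t\Psi(x)$, which identifies the limit. ∎

### 5.2 The limiting semigroup

The exponential mixing theorem of [TW] is proved for a cubic nonlinearity, so we derive what we need directly.

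**Lemma 12.** For $t>0$, $\mathsf P_t(x,\cdot)\ll\mu$ for all $x$, and $\mathsf P_t$ is compact on $L^2(\mu)$. We have $\lambda_1>0$. The map $t\mapsto\|\mathsf P_t(x,\cdot)-\mu\|_{TV}$ is continuous on $(0,\infty)$, and $d$ is a decreasing homeomorphism from $(0,\infty)$ onto $(0,1)$.

*Proof.* If $\mu(A)=0$, then $\mathsf P_t\mathbf 1_A$ is continuous and vanishes $\mu$-almost everywhere. Since $\mu$ has full support, it vanishes everywhere. We now identify $\mathsf P_t(x,\cdot)$ with its density.

Part (a) bounds $\int\|y\|_{\mathcal C^{-\nu/2}}\mathsf P_t(x,dy)$ uniformly over trigonometric polynomials $x$. By (K1) and lower semicontinuity, the bound holds for all $x$. So $\{\mathsf P_t(x,\cdot)\}_x$ is tight.

By (K2), the map $\rho\mapsto\rho\mathsf P_{t/2}$ is continuous from the weak topology to $L^1(\mu)$. Hence the closure $\mathcal K_t$ of $\{\mathsf P_t(x,\cdot)\}_x$ in $L^1(\mu)$ is compact.

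The operator $\mathsf P_t$ maps the unit ball of $L^1(\mu)$ into the closed absolutely convex hull of $\mathcal K_t$. It is therefore compact on $L^1$. It is also bounded on $L^\infty$, so it is compact on $L^2$ by Krasnoselskii's interpolation theorem. The semigroup is strongly continuous on $L^1$, uniformly on each $\mathcal K_s$. This gives the continuity of both distances.

If $\mathsf P_t\mathbf 1_A=\mathbf 1_A$ almost everywhere, then $\mathsf P_t\mathbf 1_A$ is a continuous $\{0,1\}$-valued function on the connected space $E$, hence constant. So the semigroup is ergodic and $\lambda_1>0$.

A symmetric ergodic Markov semigroup is positivity improving [RS, Theorem XIII.44]. Since $\mathcal K_s\subset\mathsf P_{s/2}\mathcal K_{s/2}$, every element of $\mathcal K_s$ is positive almost everywhere. By compactness, the total variation diameter $\bar d(s)$ of $\mathcal K_s$ is less than one.

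We have $d(s)\le\bar d(s)$ and $d(t+s)\le\bar d(s)d(t)$. Also $d(t)>0$, because $\mathsf P_t$ is injective on $L^2$. So $d$ decreases strictly to zero. Finally $d(0+)=1$, since $\mathsf P_t(x,\cdot)\to\delta_x$ weakly and $\mu$ has no atoms. ∎

### 5.3 Parts (b) and (c)

Let $t_\gamma\to\infty$, with arbitrary initial laws. Fix $T$ and restart the chain at time $t_\gamma-T$. By §5.1, every limit point of $\operatorname{Law}X_\gamma(t_\gamma)$ has the form $\rho\mathsf P_T$, so it lies within $d(T)$ of $\mu$. As $T$ is arbitrary, it equals $\mu$. By §5.1 again, $X_\gamma(t_\gamma+\cdot)$ converges to the stationary solution.

Starting from $\pi_\gamma$ gives the weak convergence in (b). The moment bound in (a) then gives convergence of the correlation functions.

To prove the uniform statement in (c), it suffices to consider sequences $t_\gamma\to t_\infty\in[0,\infty]$. If $t_\infty<\infty$, both laws converge to that of $\Phi(t_\infty+\cdot)$, because the data are prepared and $\Phi$ has continuous paths. If $t_\infty=\infty$, both converge to the law of the stationary solution. ∎

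### 5.4 Part (d)

Take any initial configurations $\sigma_\gamma$, and pass to a subsequence as in (19). Total variation decreases under the map $\sigma\mapsto X_\gamma$ and is weakly lower semicontinuous. Hence
$$\liminf\|P^\gamma_t(\sigma_\gamma,\cdot)-\pi_\gamma\|_{TV}\ge\|\rho_t-\mu\|_{TV}.\tag{20}$$

Let $s<\min(1,t/2)$. Apply Corollary 11 to the chain started from $\sigma_\gamma$ and to the stationary chain. It gives
$$\|P^\gamma_t(\sigma_\gamma,\cdot)-\pi_\gamma\|_{TV}\le6\delta+\sup_\varphi\big|\mathbb E_{\sigma_\gamma}\varphi(X_\gamma(t-s))-\pi_\gamma(\varphi\circ X_\gamma)\big|,$$
where $\varphi$ ranges over the $A$-Lipschitz functions $E\to[0,1]$. Weak convergence is uniform over this class. Letting $\gamma\to0$ and then $\delta\to0$, we get
$$\limsup\|P^\gamma_t(\sigma_\gamma,\cdot)-\pi_\gamma\|_{TV}\le\|\rho_{t-s}-\mu\|_{TV}\le d(t-2s).\tag{21}$$

For prepared data, $\rho_t=\mathsf P_t(x,\cdot)$. The assertion for such data follows from (20), (21) and Lemma 12 by letting $s\to0$.

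Choosing $\sigma_\gamma$ to attain $d_\gamma(t)$ in (21) gives $\limsup d_\gamma(t)\le d(t)$. Conversely, (20) gives $\liminf d_\gamma(t)\ge\|\mathsf P_t(x,\cdot)-\mu\|_{TV}$ for every trigonometric polynomial $x$. By density and (K2), the supremum over such $x$ is $d(t)$. ∎

### 5.5 Part (e)

*Upper bound.* Approximate the first $j+1$ orthonormal eigenfunctions of $\mathsf P_1$ in $L^2(\mu)$ by functions $\varphi_0,\dots,\varphi_j\in C_b(E)$. The stationary processes converge, so for $t=0$ and $t=1$,
$$\langle\varphi_i\circ X_\gamma,P^\gamma_t(\varphi_k\circ X_\gamma)\rangle_{\pi_\gamma}\to\langle\varphi_i,\mathsf P_t\varphi_k\rangle_\mu.$$
The min–max principle for $P_1^\gamma$ gives $\limsup\lambda^\gamma_j\le\lambda_j$.

*Lower bound.* Pass to a subsequence along which $\lambda_i^\gamma\to\bar\lambda_i<\infty$ for $i\le j$. Choose orthogonal eigenfunctions $f^\gamma_i$, normalised by $\|f_i^\gamma\|_\infty=1$. Fix $i$ and drop it from the notation.

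Choose $\sigma_\gamma$ with $|f^\gamma(\sigma_\gamma)|=1$, and put $\pi'_\gamma=P_1^\gamma(\sigma_\gamma,\cdot)$. Then $\pi'_\gamma(|f^\gamma|)\ge e^{-\lambda^\gamma}$. Along a further subsequence, the law of $X_\gamma$ under $\pi'_\gamma$ converges to $\rho_1=\rho_{1/2}\mathsf P_{1/2}\ll\mu$.

Since $f^\gamma=e^{\lambda^\gamma}P_1^\gamma f^\gamma$, Corollary 11 approximates $f^\gamma$ in $L^1(\pi_\gamma+\pi'_\gamma)$, to any given accuracy, by uniformly Lipschitz functions of $X_\gamma$. We truncate these functions to $[-1,1]$. By the Arzelà–Ascoli theorem, tightness and a diagonal argument, there are continuous $\varphi_k:E\to[-1,1]$, independent of $\gamma$, such that along a subsequence
$$\limsup_{\gamma\to0}\,(\pi_\gamma+\pi'_\gamma)\big(|f^\gamma-\varphi_k\circ X_\gamma|\big)\le1/k.\tag{22}$$

By (22), $(\varphi_k)$ is Cauchy in $L^1(\mu+\rho_1)$. Its limit $f$ satisfies $\rho_1(|f|)\ge e^{-\bar\lambda}>0$. Since $\rho_1\ll\mu$, the function $f$ is nonzero in $L^2(\mu)$.

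For $\psi\in C_b(E)$, (22) allows us to pass to the limit in
$$\mathbb E_{\pi_\gamma}[\psi(X_\gamma(0))f^\gamma(\sigma(1))]=e^{-\lambda^\gamma}\pi_\gamma\big((\psi\circ X_\gamma)f^\gamma\big).$$
This gives $\mathsf P_1f=e^{-\bar\lambda}f$. Orthogonality of the $f_i^\gamma$ passes to the limit in the same way.

We have found $j+1$ orthogonal nonzero eigenfunctions, with eigenvalues $\bar\lambda_0\le\dots\le\bar\lambda_j$. Hence $\lambda_j\le\bar\lambda_j$. This completes the proof of the Theorem. ∎

## 6. Stable multicritical points of every order

For every $n$ there is an $n$-state model satisfying (A1) and (A2), with arbitrary $\mathfrak a_1,\dots,\mathfrak a_{2n-3}$ and with $\mathfrak a_{2n-1}=-n!/(2n-1)!$.

Let $\beta_c=1$, and let $\zeta_0$ be the $n$-point Gauss–Hermite quadrature of the standard normal law. Its Jacobi matrix has off-diagonal entries $\sqrt1,\dots,\sqrt{n-1}$. So its moment $m_{2k}$ counts the pairings of $\{1,\dots,2k\}$ in which at most $n-1$ arcs pass over any gap. The moments of order below $2n$ are therefore Gaussian, and $m_{2n}=(2n-1)!!-n!$.

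Deleting the arc that contains the last point shows that $m_{2k+2}\le(2k+1)m_{2k}$. The inequality is strict for $k=n-1$. The moment generating function $\mathcal M$ thus satisfies $\mathcal M'(h)<h\mathcal M(h)$ for $h>0$, which is (A2).

Let $c_{2k}$ denote the cumulants of $\zeta_\gamma$, and require $c_2=1$. The coefficient of $u^{2k-1}$ in $F$ is
$$\gamma^{2k-2n}\Big(\frac{\beta^{2k-1}c_{2k}}{(2k-1)!}-\mathbf 1_{k=1}\Big).$$
Matching these coefficients with those of $\mathcal P$ for $k<n$ prescribes $\beta-1$ and $c_4,\dots,c_{2n-2}$, all of size $O(\gamma^2\ell)$.

Let $\zeta_\gamma$ be the $n$-point Gaussian quadrature for the resulting moments, with odd moments zero. It depends smoothly on the moments near their Gaussian values. Hence $c_{2n}=-n!+O(\gamma^2\ell)$, and (A1) holds.

For $n=2$ this is the Ising model. For $n=3$ it is the tricritical Blume–Capel model, up to the scale of the spins. For $n\ge4$, property (A3) is the scalar case of the main theorem of the preprint [I]. That theorem covers symmetric unit-variance single-spin laws with bounded support, provided the renormalised coefficients converge at a polynomial rate and the leading one is negative. With this input, the Theorem holds for these models at every order $n$.
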